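\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
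\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Drig}{D_{\mathrm{rig}}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title[Local indecomposability in families]{Local indecomposability in families of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Greenberg's question, Hida families, partial weight one}
\subjclass[2020]{11F80, 11F33, 11F41}

\begin{abstract}
Let $F$ be a totally real field and $p$ a prime. Greenberg asked whether an ordinary newform whose Galois representation splits locally at $p$ must have complex multiplication. We settle the analogue of this question for Hilbert modular Hida families: a nearly ordinary family which splits at one place above $p$ has complex multiplication. No hypothesis is made on $F$, $p$, the level or the residual representation. We deduce this from a finiteness theorem for newforms which need only be ordinary at the places under consideration. For instance, if $F_v=\Q_p$ and we fix the central character and the weights and level away from $v$, then only finitely many newforms without complex multiplication, of any weight and level at $v$, are split at $v$.
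\end{abstract}

\maketitle
\tableofcontents

%======================================================================
\section{Introduction}

\subsection{Greenberg's question in families}
Let $F$ be a totally real field, $p$ a prime, and $\rho_\pi$ the $p$-adic Galois representation attached to a Hilbert newform $\pi$ over $F$. If $\pi$ is ordinary at a place $v\mid p$, then $\rho_\pi|_{G_v}$ is reducible. If moreover $\pi$ has complex multiplication (CM), it is a sum of two characters. Greenberg asked whether such a splitting forces CM \cite[Question~1]{GV04}. This is open even for $F=\Q$; see \cite{CWE22,Mak26} for cases proved under hypotheses on class groups.

Ghate and Vatsal \cite{GV04} proved the analogous statement for Hida families over $\Q$, for odd $p$ and under hypotheses on the residual representation. With Balasubramanyam \cite{BGV13} they extended it to fields in which $p$ splits completely, again under residual hypotheses, and for families which split at all the places above $p$. Building on work of Hida \cite{Hid13}, Zhao \cite{Zha14} answered Greenberg's question in parallel weight two, provided that $[F:\Q]$ is odd or $\pi$ is square-integrable at a finite place. He deduced the statement for families under the same proviso, whose role is to supply an abelian variety. A family of tame level one over a real quadratic field in which $p$ is inert need not be covered by any of these results. Nor do they apply to a family whose weights away from $v$ are fixed and different from $2$. In this paper we treat all Hida families, as well as these smaller families.

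\subsection{Setting}
We identify $\C$ with $\C_p$. Let $\Sigma$ be the set of embeddings of $F$, and $\Sigma_v$ the set of those which induce $v\mid p$. For a nonempty set $S$ of places above $p$, put
\[
\Sigma_S=\bigcup_{v\in S}\Sigma_v,\qquad F_S=\prod_{v\in S}F_v,\qquad \cO_S=\prod_{v\in S}\cO_v,\qquad N=\prod_{\tau\in\Sigma_S}\tau:F_S^\times\to\Q_p^\times .
\]
A \emph{newform} is a cuspidal automorphic representation $\pi$ of $\GL_2(\A_F)$, with central character $\omega$ of finite order, whose archimedean components are discrete series of weights $k_\tau\geq2$. The $k_\tau$ are congruent modulo $2$ to an integer $w\in\{0,1\}$ determined by $\omega$, and we put $m_\tau=(k_\tau-2-w)/2$. We normalize $\rho_\pi$ so that $\tr\rho_\pi(\Frob_\fq)$ is $(\Nm\fq)^{(1+w)/2}$ times the trace of the Satake parameter. Then $\det\rho_\pi=\omega\cyc^{-1-w}$.

A \emph{refinement} of $\pi$ at $v$ is a smooth character $\chi$ of $F_v^\times$ such that $\chi(y)|y|^{1/2}\mathbf 1_{\cO_v}(y)$ lies in the Kirillov model of $\pi_v$. Its \emph{parameter} is the character
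\[
\delta_v(y)=\chi(y)\,|y|^{-(1+w)/2}\prod_{\tau\in\Sigma_v}\tau(y)^{m_\tau}.
\]
We say that $\pi$ is \emph{ordinary} at $v$ if some parameter takes values in the $p$-adic units; this is often called nearly ordinary. That parameter is then unique, and $\rho_\pi|_{G_v}$ is an extension of $\delta'_v=\det\rho_\pi/\delta_v$ by $\delta_v$. We say that $\pi$ is \emph{split} at $v$ if it is ordinary at $v$ and this extension splits. We write $\delta=\prod_{v\in S}\delta_v$ and $\delta'=\prod_{v\in S}\delta'_v$.

Fix $S$, an ideal $\fn$ prime to $S$, a character $\omega$, integers $k_\tau\geq2$ for $\tau\notin\Sigma_S$, and a character $\varepsilon$ of $\cO_S^\times$ of finite order. We consider two conditions on $\pi$.
\begin{itemize}
\item[(L)] The central character of $\pi$ is $\omega$, its conductor away from $S$ divides $\fn$, and its weight at each $\tau\notin\Sigma_S$ is $k_\tau$.
\item[(O)] $\pi$ is ordinary at each $v\in S$, and the restriction of $\varepsilon^{-1}\delta/\delta'$ to $\cO_S^\times$ factors through $N$.
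\end{itemize}
Under (O) the weights at the $\tau\in\Sigma_S$ are equal. Their common value is arbitrary, and the level at $S$ is not bounded. If $S=\{v\}$ and $F_v=\Q_p$, then (O) only says that $\pi$ is ordinary at $v$.

\subsection{The finiteness theorem}

\begin{maintheorem}\label{thm:A}
Only finitely many newforms without CM satisfy \textup{(L)} and \textup{(O)} and are split at every $v\in S$.
\end{maintheorem}

The prime $p$ may be $2$ and may ramify in $F$, and the residual representations are unrestricted. At the places above $p$ outside $S$, the forms need not be ordinary or of finite slope.

Several ideas in the proof are due to others. Passing through weight one is the method of \cite{GV04,BGV13}. Our construction of companion points extends Bergdall's proof \cite{Ber14} of a theorem of Breuil and Emerton \cite{BE10}; for Hilbert modular forms see also \cite{Hsu19}, and \cite{Din19} under Taylor--Wiles hypotheses. The gluing of overconvergent forms goes back to Buzzard and Taylor \cite{BT99}, and was carried out in parallel weight one by Pilloni and Stroh \cite{PS16a}. In using the Hodge--Tate period map and the Kirillov model we follow Pan \cite{Pan22}. Stubley \cite{Stu21} used the automatic ordinarity of the Galois conjugates of a weight one form, together with Loxton's theorem, to bound Hecke fields in higher weight, and he proposed doing the same in partial weight one. He concludes by means of Hida's characterization of CM families by their Hecke fields (see \cite{Hid11}). We conclude by a direct argument, whose last step, the comparison of several members of a family, is modelled on Hida's. The main new points are the gluing argument of Proposition~\ref{prop:glue}, which works at a subset of the places above $p$ and in any level, and the uniform bound of Lemma~\ref{lem:terms}.

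\subsection{Hida families}
A \emph{Hida family} is an irreducible component $\J$ of the universal nearly ordinary cuspidal Hecke algebra of some tame level \cite{Hid89}. It carries a representation $\rho_\J$ of $G_F$ over an algebraic closure of its function field, and it \emph{has CM} if $\rho_\J$ is induced from a quadratic extension.

\begin{maintheorem}\label{thm:B}
Let $F$ be any totally real field and $p$ any prime. If $\J$ is a Hida family and $\rho_\J|_{G_v}$ is a sum of two characters for one place $v\mid p$, then $\J$ has CM.
\end{maintheorem}

It follows that, for ordinary newforms of fixed level, Greenberg's question has a positive answer outside a set of weights of density zero (Corollary~\ref{cor:density}). Theorem~\ref{thm:A} also removes the hypotheses on $p$ and on the residual representation from the theorem of \cite{BGV13} (Corollary~\ref{cor:finite}).

\begin{remark}
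Theorem~\ref{thm:A} is stronger than Theorem~\ref{thm:B}, because a proper closed subset of a Hida family could contain a whole line of classical weights. Neither theorem answers Greenberg's question for a given newform. We also do not recover Zhao's result for one-variable families of parallel weight which split at only one of several places above $p$. Our proofs use neither \cite{Hid13,Zha14} nor any modularity lifting theorem.
\end{remark}

\subsection{Strategy}
Infinitely many split forms give a curve in the Hecke algebra of forms which are ordinary at $S$. We have to show that this curve has CM.

\medskip\noindent\textbf{Companion points and weight one.} At a split point, $\delta_v$ may be exchanged with $\delta'_v$ at any set of places of $S$ without leaving the Hecke algebra (Corollary~\ref{cor:comp}). This persists along the curve. At the points of weight one at $S$, it gives overconvergent forms whose $q$-expansions differ by smooth characters. These glue to a classical form.

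\medskip\noindent\textbf{Hecke fields.} The resulting forms have partial weight one, so in general no Artin representation is attached to them. However, their Galois conjugates over a fixed number field remain ordinary at $S$. We show that this property spreads to all weights. It implies that certain traces of Frobenius along the curve are exponential polynomials with a bounded number of terms, which is incompatible with large monodromy.

\subsection{Organisation}
Section~\ref{sec:prelim} contains two elementary lemmas. Companion points are constructed in Section~\ref{sec:comp}, and classical forms of partial weight one in Section~\ref{sec:one}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}. Section~\ref{sec:appl} contains the proof of Theorem~\ref{thm:B} and the corollaries.

\subsection*{Notation}
We put $d=[F:\Q]$, and write $\fd$ for the different, $\Nm$ for the absolute norm and $G_v$ for a decomposition group. Frobenius elements are geometric and correspond to uniformizers under class field theory. The field $E$ is a finite extension of $\Q_p$, enlarged when needed, with ring of integers $\cO$, and $\Lambda=\cO[[t-1]]$. Points of an $\cO$-algebra are $\overline\Q_p$-valued. We use local--global compatibility for $\rho_\pi$ at all places, including those above $p$ \cite{Ski09}.

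%======================================================================
\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier transforms}
Let $\psi$ be a nontrivial additive character of $F_v$. For $h\in C_c^\infty(F_v)$ put $\hat h(y)=\int h(x)\psi(-xy)\,dx$, with the self-dual measure.

\begin{lemma}\label{lem:fourier}
Let $\chi\neq1$ be a smooth character of $F_v^\times$ and let $B\subset F_v$ be finite. There are $h,h'\in C_c^\infty(F_v)$, both vanishing on $B$, such that $\hat h+\chi\hat h'=\mathbf 1_{\cO_v}$ on $F_v^\times$.
\end{lemma}

\begin{proof}
The functions $\psi(xy)$ and $\chi(y)\psi(xy)$ of $y\in F_v^\times$, for $x\in B$, are linearly independent. Indeed, suppose that $\sum_x(a_x+b_x\chi(y))\psi(xy)=0$. Choose a fractional ideal $L$ on which the characters $\psi(x\,\cdot)$ are distinct. For $|y_0|$ large, $\chi$ is constant on $y_0+L$, so $a_x+b_x\chi(y_0)=0$. As $\chi$ takes at least two values on such $y_0$, we get $a_x=b_x=0$.

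We can therefore find $\phi\in C_c^\infty(F_v^\times)$ with
\[
\int\phi(y)\psi(xy)\,dy=0,\qquad\int\chi(y)\phi(y)\psi(xy)\,dy=\int_{\cO_v}\psi(xy)\,dy\qquad(x\in B).
\]
Define $h$ and $h'$ by $\hat h=\mathbf 1_{\cO_v}-\chi\phi$ and $\hat h'=\phi$.
\end{proof}

\subsection{Exponential polynomials}
An \emph{exponential polynomial} is a finite sum $\sum_jc_jt^{s_j}$ with $c_j\in\overline\Q$ and $s_j\in\Z_p$. We use the following theorem of Monsky \cite[Lemma~1.5 and Theorem~2.6]{Mon81}. The zeros in $\mu_{p^\infty}^n$ of an element of $\cO[[z_1-1,\dots,z_n-1]]$ form a finite union of cosets of subgroups $L\otimes\mu_{p^\infty}$, where $L$ is a direct summand of $\Z_p^n$.

\begin{lemma}\label{lem:rigid}
Let $\I\supset\Lambda$ be a finite $\Lambda$-algebra which is a domain and remains so when $\cO$ is enlarged. Let $b\in\I[1/p]$, let $K$ be a number field and let $r,C>0$. Suppose that there are infinitely many points $x$ of $\I$ such that $\zeta_x=t(x)$ lies in $\mu_{p^\infty}$ and $b(x)$ is an algebraic integer, of degree at most $r$ over $K(\zeta_x)$, with all its conjugates of absolute value at most $C$.

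Then $b$ is a root of a monic polynomial of degree at most $r$ whose coefficients are exponential polynomials. If $K=\Q$, the $c_j$ in these coefficients can be taken to be algebraic integers.
\end{lemma}

\begin{proof}
The order of $\zeta=\zeta_x$ is unbounded, so we may assume that $K\cap\Q(\zeta)$ is a fixed field $K_0$. Choose a basis $e_i\in\cO_K$ of $K/K_0$, with $e_1=1$ if $K=\Q$, and let $e_i^*$ be the dual basis. Each coefficient of the minimal polynomial of $b(x)$ over $K(\zeta)$ has the form $\sum e_i^*\beta_i$, where the $\beta_i\in\Z[\zeta]$ have bounded conjugates.

Each $\beta_i$ is a sum of boundedly many terms $\pm\zeta^n$; this is a special case of Loxton's theorem \cite{Lox72}. To see it, let $\zeta$ have order $p^m$ and write $\beta_i=\sum_{0\le j<p^{m-1}}y_j\zeta^j$ with $y_j\in\Z[\mu_p]$. The mean of $|\sigma\beta_i|^2$ over $\sigma$ is the sum of the means of the $|\sigma y_j|^2$. So boundedly many $y_j$ are nonzero, and they lie in a finite set.

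After passing to an infinite subset, we obtain a fixed polynomial $Q(Y,z_1,\dots,z_n)$ over $K$ (over $\Z$ if $K=\Q$), monic of degree at most $r$ in $Y$, and integers $n_j(x)$, such that
\[
Q\big(b(x),\zeta_x^{n_1(x)},\dots,\zeta_x^{n_n(x)}\big)=0 .
\]
The norm from $\I$ to $\Lambda$ of $Q(b,z)$ is a power series $R(t,z)$ with bounded coefficients, and it vanishes at the points $(\zeta_x,\zeta_x^{n_1(x)},\dots)$. By Monsky's theorem it vanishes on a coset of some $L\otimes\mu_{p^\infty}$ containing infinitely many of them. The order of each of these points is the order of its first coordinate, so $L$ contains a vector $(1,s_1,\dots,s_n)$. Hence $R(t,\xi_1t^{s_1},\dots,\xi_nt^{s_n})=0$ for suitable roots of unity $\xi_j$. As $\I$ is a domain, $Q(b,\xi_1t^{s_1},\dots,\xi_nt^{s_n})=0$.
\end{proof}

%======================================================================
\section{Ordinary parts and companion points}\label{sec:comp}

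In Sections~\ref{sec:comp} and~\ref{sec:one} we assume that $d$ is even. We fix the data in (L), and we enlarge $\fn$ so that it is divisible by the places above $p$ outside $S$.

\subsection{Ordinary parts at the places of $S$}
Let $D$ be the quaternion algebra over $F$ ramified exactly at the infinite places. Let $V$ be the dual of $\bigotimes_{\tau\notin\Sigma_S}\mathrm{Sym}^{k_\tau-2}\otimes\det^{m_\tau+2-k_\tau}$ over $E$. Let $\mathcal C$ be the Banach space of continuous functions $\varphi:D^\times\backslash\GL_2(\A_F^\infty)\to V$ with central character $\omega\cyc^{-w}$ such that $\varphi(gu)=u_p^{-1}\varphi(g)$ for $u$ in the prime-to-$S$ part of $K_1(\fn)$. The group $\GL_2(F_S)$ acts on $\mathcal C$ by right translation.

Let $N_0$ be the group of upper unipotent matrices over $\cO_S$. On $\mathcal C^{N_0}$ we have the operators $T_\fq$, for $\fq\nmid\fn p$, and
\[
U_y=\sum_{b\in\cO_S/y}\begin{pmatrix}y&b\\0&1\end{pmatrix}\qquad(y\in\cO_S\cap F_S^\times).
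\]
They preserve a lattice. We write a system of eigenvalues as $x=(\rho,\delta)$, where $T_\fq$ acts by $\tr\rho(\Frob_\fq)$ and $U_y$ acts by $\delta(y)$. By the Jacquet--Langlands correspondence, a newform satisfying (L), with a refinement at each $v\in S$, gives the system $(\rho_\pi,\delta)$, where $\delta$ is the parameter. In particular, parameters are $p$-adically integral on $\cO_S\cap F_S^\times$.

For any $x$ with $\delta$ a character of $F_S^\times$, put $\delta'=\det\rho/\delta$. Define the weights $k_\tau(x)$, for $\tau\in\Sigma_S$, by requiring that $\delta/\delta'=\prod\tau^{k_\tau(x)-1}$ near $1$.

Let $\T$ be the reduced quotient of the closed $\cO$-algebra generated by these operators on the $U_p$-ordinary part of $\mathcal C^{N_0}$. It carries the pseudo-representation $\tr\rho$ and the character $\delta$. Hida's theory \cite{Hid89} gives the following.
\begin{enumerate}[label=(H\arabic*)]
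\item\label{H1} $\T$ is finite over $\cO[[\cO_S^\times]]$, and each of its irreducible components dominates a component of this ring.
\item\label{H2} If the $k_\tau(x)$ are integers $\geq2$, then $x$ has an eigenvector which is locally algebraic under $\SL_2(F_S)$. If moreover $k_\tau(x)\equiv w\pmod 2$, then $x$ comes from a newform satisfying (L) which is ordinary at $S$.
\end{enumerate}
The proofs use only the operators at $S$ and are the same as when $S$ contains all the places above $p$. The operator $U_p$ contracts the level at $S$ and, modulo powers of $p$, projects the coefficient module onto its highest weight line, while a small open subgroup of the torus acts freely on the double cosets. Ordinary parts at a subset of the places above $p$ are also used in \cite[\S3.3]{Die26}.

\subsection{Forms of finite slope}
Let $\cE$ be the set of systems of eigenvalues with $\delta(p)\neq0$ on the locally analytic vectors of $\mathcal C^{N_0}$. Those for which $\delta$ takes unit values are points of $\T$. Let $\cR$ be the Robba ring of $F_v$ and $\bt$ the usual period. For $\tau\in\Sigma_v$, let $\bt_\tau$ be its $\tau$-part, so that $\bt_\tau\cR\simeq\cR(\tau)$ \cite[\S6.2]{KPX14}. We use three facts. For the first two see \cite[Part~III]{Buz07}, and \cite{Loe11} for the version in which only some places vary.
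\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Let $x\in\cE$ and $\kappa=\delta|_{\cO_S^\times}$. Over a small polydisc $\Omega$ around $\kappa$ in the space of characters of $\cO_S^\times$, the locally analytic forms have a Hecke-stable direct summand $M$ which is finite free over $\cO(\Omega)$, has constant slope, and whose fibre at $\kappa$ is the generalized eigenspace of $x$.
\item\label{E2} If $k_\tau$ is an integer $\geq2$, the $(k_\tau-1)$-st power $\theta_\tau$ of the lowering operator at $\tau$ preserves $N_0$-invariance and commutes with the $T_\fq$. It changes $\delta$ into $\delta\tau^{1-k_\tau}$. Slopes are nonnegative, so $\theta_\tau$ kills the forms of a given slope when $k_\tau$ is large. A form of locally algebraic weight with all $k_\tau\geq2$ is classical if it is killed by every $\theta_\tau$.
\item\label{E3} For a cuspidal classical point there is a nonzero map $\cR(\delta_v)\to\Drig(\rho|_{G_v})$, given by the refinement. The $(\varphi,\Gamma)$-cohomology of a family over an affinoid is a perfect complex compatible with base change \cite[Theorems~4.4.3 and~4.4.5]{KPX14}. So the existence of such a map is a Zariski closed condition.
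\end{enumerate}

\subsection{Companion points}

\begin{proposition}\label{prop:comp}
Let $x=(\rho,\delta)\in\cE$, with $\rho$ irreducible and $\delta$ locally algebraic. Let $v\in S$ and $\tau\in\Sigma_v$, and suppose that $k=k_\tau(x)\geq2$. If every map $\cR(\delta_v)\to\Drig(\rho|_{G_v})$ has image in $\bt_\tau\Drig(\rho|_{G_v})$, then $(\rho,\delta\tau^{1-k})\in\cE$.
\end{proposition}

\begin{proof}
Suppose not. Take $\Omega$ and $M$ as in \ref{E1}; we shrink $\Omega$ freely. Let $A\subset\mathrm{End}(M)$ be the $\cO(\Omega)$-algebra generated by the Hecke operators, and put $\lambda=k_\tau-k\in\cO(\Omega)$. As $\rho$ is irreducible, it extends to a representation $\rho_A$ over $A$ with irreducible specializations.

The module $\theta_\tau(M/\lambda M)$ lies in a finite projective module of forms of bounded slope over $\{\lambda=0\}$. By our assumption, its support has no point above $\kappa$. We may therefore assume that it is zero. By \ref{E2}, the fibre $M_y$ then consists of classical forms for a Zariski dense set of $y$ in $\{\lambda=0\}$.

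Put $\mathcal D=\Drig(\rho_A|_{G_v})(\delta_{A,v}^{-1})$. For $n$ large, let $L$ be the component of $D^+_{\mathrm{dif},n}(\mathcal D)/\bt^k$ at an embedding of $F_v(\mu_{p^n})$ which extends $\tau$. It is a finite projective $A$-module, on which the Lie algebra of $\Gamma$ acts through an operator $\nabla$ with $\nabla\bt=\bt$. The $T_\fq$ act semisimply on classical forms. So for $y$ as above, $\rho_A$ is a constant deformation over the image of $A$ in $\mathrm{End}(M_y)$, and $\mathcal D$ is de Rham over this ring. Consequently
\[
Q(\nabla)=\prod_{|i|<k}(\nabla-i)
\]
vanishes on $L\otimes_AM_y$. By density, $Q(\nabla)L\subset\mathfrak bL$, where $\mathfrak b$ is the annihilator of $M/\lambda M$ in $A$. For $b\in\mathfrak b$ the operator $b/\lambda$ preserves $M$, so it is integral over $\cO(\Omega)$.

Choose a smooth connected affinoid curve mapping to $\Sp A$, with a point $c$ above $x$, on which $\lambda$ is not identically zero. Let $B$ be its completed local ring at $c$. This is a discrete valuation ring, so $\mathfrak bB\subset\lambda B$. Classical points are dense in $\Sp A$. Hence the eigenvalues of $\nabla$ on the $i$-th $\bt$-adic graded piece of $L\otimes B$ are $i$ and $i+1-k-\lambda$.

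Let $L_0\subset L\otimes B$ be the direct summand on which $\nabla$ is nilpotent modulo the maximal ideal of $B$. It has rank two. The operator $\nabla$ is $-\lambda$ on the line $L_1=L_0\cap\bt(L\otimes B)$, and it is $0$ on $L_0/L_1$. On $L_0$, the operator $Q(\nabla)$ is $\nabla$ times an automorphism, so $\nabla L_0\subset\lambda L_0\cap L_1=\lambda L_1$. Thus $e=-\nabla/\lambda$ is a projector of $L_0$ onto $L_1$.

By \ref{E3}, the module $H^0(\mathcal D)$ over the curve is nonzero. Dividing by a power of a uniformizer at $c$, we find in it an element $s$ whose specialization $s_c$ is nonzero. The image of $s$ in $L\otimes B$ is killed by $\nabla$, so it lies in $L_0$ and is killed by $e$. On the other hand, the hypothesis says that the image of $s_c$ lies in the fibre of $L_1$, where $e$ is the identity. So the image of $s_c$ in the fibre of $L$ is zero.

This is impossible. The map $\cR\to\mathcal D_c$ defined by $s_c$ is injective, so $s_c$ gives a nonzero element in each component of $D^+_{\mathrm{dif},n}(\mathcal D_c)$. This element is killed by $\nabla$. But on the $\tau$-components $\nabla$ is injective on $\bt^kD^+_{\mathrm{dif},n}(\mathcal D_c)$, where its eigenvalues are positive.
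\end{proof}

For a point $x=(\rho,\delta)$ of $\T$ and $I\subset S$, put $x_I=\big(\rho,\prod_{v\in I}\delta'_v\prod_{v\notin I}\delta_v\big)$.

\begin{corollary}\label{cor:comp}
If $x$ comes from a newform $\pi$ which is split at every $v\in S$, then each $x_I$ is a point of $\T$.
\end{corollary}

\begin{proof}
Each $\pi_v$, $v\in S$, is a principal series, and its second refinement has parameter $\delta'_v\prod_{\sigma\in\Sigma_v}\sigma^{k_\sigma-1}$. Start from the classical point of $\cE$ which uses this refinement at the places of $I$. For $v\in I$ and $\tau\in J\subset\Sigma_v$, consider a map
\[
\cR\Big(\delta'_v\prod_{\sigma\in J}\sigma^{k_\sigma-1}\Big)\longrightarrow\cR(\delta_v)\oplus\cR(\delta'_v).
\]
By \cite[Proposition~6.2.8]{KPX14}, its second component is divisible by $\bt_\tau$, and its first component vanishes unless $\delta_v/\delta'_v=\prod_{\sigma\in\Sigma_v}\sigma^{k_\sigma-1}$. This equality fails, as $\delta_v/\delta'_v$ takes unit values. So Proposition~\ref{prop:comp} lets us remove the elements of $J$ one at a time. We end with $x_I\in\cE$, and its character takes unit values.
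\end{proof}

%======================================================================
\section{Classicality in partial weight one}\label{sec:one}

\subsection{The period map}
For a neat congruence subgroup $\Gamma\subset\SL(\cO_F\oplus\fd^{-1})$, let $X_\Gamma$ be the Hilbert modular variety $\Gamma\backslash\mathfrak H^\Sigma$ over $\C_p$, and $X_\Gamma^*$ its minimal compactification. We regard them as Berkovich spaces. The group $\SL_2(F)$ acts on the tower of the $X_\Gamma^*$.

Over the tower, the rational Tate module of the universal abelian variety has a basis $e,e'$ over $F\otimes\Q_p$, given by the complex periods $z$ and $1$. The Hodge--Tate map sends $e,e'$ to sections $s_\tau,s'_\tau$ of the Hodge line bundle $\underline\omega_\tau$ without common zero. The ratios $z_\tau=s_\tau/s'_\tau$ define a continuous $\SL_2(F)$-equivariant map from the tower to $(\PP^1)^\Sigma$. On the Tate chart at the cusp $\infty$ we have $z_\tau=\infty$, and $s_\tau$ is the canonical differential used to define $q$-expansions. The following facts are obtained by pulling back from the Siegel case.
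\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The fibre over $\infty=(\infty,\dots,\infty)$ consists of the ordinary points, including those of toric reduction, at which $e'$ spans the multiplicative part \cite[Lemmas~3.3.6 and~3.3.19]{Sch15}.
\item\label{P2} The preimage of a product of affinoid domains of $\A^1$ comes from an affinoid in some $X_\Gamma^*$. On it, the $z_\tau$ are uniform limits of functions of finite level \cite[Theorem~3.3.18]{Sch15}.
\item\label{P3} The sections $s_\tau,s'_\tau$ extend to the toroidal compactifications, and are locally uniform limits of sections of finite level \cite[\S1]{PS16b}.
\end{enumerate}

A \emph{domain} is a product $W=\prod W_\tau$ of connected open subsets of $\PP^1$ containing $\infty$, which is stable under some congruence subgroup. The intersection of two domains is a domain. For small $\Gamma$, the preimage of $W$ comes from an open subset $X_\Gamma(W)\subset X_\Gamma$. A \emph{form on $W$} is a section of $\bigotimes\underline\omega_\tau^{k_\tau}$ over $X_\Gamma(W)$ for some $\Gamma$. No parity condition is imposed on the $k_\tau$. Since $d\geq2$, a form on all of $(\PP^1)^\Sigma$ is a classical Hilbert modular form, by extension across the cusps \cite{Lut74} and GAGA.

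\begin{lemma}\label{lem:conn}
$X_\Gamma(W)$ is connected. In particular, a form on $W$ is determined by its $q$-expansion at $\infty$.
\end{lemma}

\begin{proof}
As $X_\Gamma^*$ is normal, we may add the cusps. We may also take $\Gamma=\Gamma(n)$. By \ref{P1}, the image in $X_\Gamma^*$ of the fibre over $\infty$ is then a Galois cover of the tube of the ordinary Igusa scheme of $\mu_n$-level structures. This scheme has geometrically irreducible special fibre by Ribet's theorem \cite[\S4]{DR80}. The cover is given by translations, so it is totally ramified at the cusp $\infty$. Hence this image is connected, and it suffices to show that every component $Y$ meets it.

Let $z\in W$ be the period of a point above $Y$. Change coordinates by an element of $\SL_2(F)$, so that both $z$ and the old point $\infty$, now called $z^0$, lie in $\A^\Sigma$. Choose products $P\subset P'\subset W\cap\A^\Sigma$ of connected affinoids, with $z,z^0\in P$ and with $P$ in the interior of $P'$. At a deep level, \ref{P2} gives affinoids $Q\subset Q'$ above $P\subset P'$, and a map $\tilde z:Q'\to\A^\Sigma$ as close as we wish to the period map. In particular we may assume that $Q=\tilde z^{-1}(P)$.

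Now $Q$ lies in the interior of $Q'$ in a proper space. So $\tilde z:Q\to P$ has no boundary, and is therefore finite \cite[Corollary~2.5.13]{Ber90}. The part of $Q$ above $Y$ is a nonempty union of components of dimension $d$, so it maps onto $P$. Thus there are points above $Y$ with period in $P$ arbitrarily close to $z^0$. By compactness there is one with period $z^0$.
\end{proof}

\subsection{The $q$-expansion attached to a point}
Let $\fm$ be a multiple of $\fn$ prime to $S$. For a point $x=(\rho,\delta)$ of $\T$, let $T_x(\fa)$ be the Dirichlet coefficients of the $L$-series of $\rho$ away from $\fm$ and $S$. For a totally positive $\xi\in\cO_F[1/S]$ with $\xi\equiv1\pmod\fm$, let $\fa_\xi$ be the prime-to-$S$ part of $(\xi)$, and put
\[
c_x(\xi)=\delta(\xi)\,T_x(\fa_\xi)\prod_{\tau\notin\Sigma_S}\tau(\xi)^{m_\tau}.
\]
Put $c_x(\xi)=0$ for all other $\xi$, and $f_x=\sum_{\xi\in\cO_F}c_x(\xi)q^\xi$.

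We say that $x$ has \emph{weight $k$} if $k_\tau(x)=k$ for all $\tau\in\Sigma_S$. For $k\in\Z$, the character $\varepsilon_x=N^{1-k}\delta/\delta'$ of $\cO_S^\times$ then has finite order. Given an ideal $\fm'$ prime to $S$, let $M_k(\eta)$ be the space of Hilbert modular forms of weight $k$ on $\Sigma_S$ and $k_\tau$ elsewhere, for $\Gamma_1(\fm')\cap\Gamma_0(\prod_{v\in S}v^n)$ with $n$ large, with nebentypus $\eta$ at $S$.

\begin{lemma}\label{lem:qexp}
We can choose $\fm$ and $\fm'$ so that $f_x\in M_k(\varepsilon_x)$ for every $x$ of integral weight $k\geq2$. The exponent $n$ depends only on $\varepsilon_x$.
\end{lemma}

\begin{proof}
First let $k\equiv w\pmod2$, so that $x$ comes from a newform $\pi$. We choose a vector in each local Kirillov model. At $v\in S$ we take the function in the definition of the refinement. At $\fq\mid\fm$ we take the characteristic function of $1+\fm\cO_\fq$. This is obtained from the newvector by fixed upper triangular operators, so its level is bounded in terms of $\fm$. Elsewhere we take the spherical function, translated so as to have support $\cO_\fq$.

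If $\mathcal W$ is the product of these functions, the associated holomorphic form has coefficients $\mathcal W(\xi)\prod_\tau\tau(\xi)^{k_\tau/2}$. Since $\Nm\fa_\xi=|\xi|_S\prod_\tau\tau(\xi)$, they equal $c_x(\xi)$. The assertions on the level and the nebentypus follow from the local theory of newvectors.

Now let $k\not\equiv w\pmod2$. Fix a continuous character $\mu$ of $F_S^\times$ with $\mu^2=N$ near $1$. For totally positive $\xi\in F$ put $\nu(\xi)=\mu(\xi)/N(\xi)^{1/2}$, using the positive square root. This character has finite order on the totally positive units. By Chevalley's theorem \cite{Che51} it extends to a locally constant character $\nu$ of the finite ideles. We take $\fm$ divisible by the prime-to-$S$ part of its conductor.

Multiply the eigenvector of \ref{H2} by $(\nu/\mu)\circ\mathrm{Nrd}$. We obtain a classical automorphic form on $D^\times$, whose representation at each $\tau\in\Sigma_S$ involves a half-integral power of the reduced norm. Its eigenvalues are $\nu(\fa)T_x(\fa)$ and $\delta\nu_S/\mu$. Applied to its Jacquet--Langlands transfer, the construction above gives the coefficients
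\[
c_x(\xi)\,\nu_S(\xi)\,\nu(\fa_\xi)\,N(\xi)^{1/2}\mu(\xi)^{-1}=c_x(\xi).\qedhere
\]
\end{proof}

We fix such $\fm\mid\fm'$, with $\fm'$ divisible by an integer $\geq4$ prime to $p$. Choose $u\in\cO_F$ with $u\equiv1\pmod{\fm'}$, such that $a=u^2$ is a unit outside $S$ and $a\cO_S=p^h\cO_S$ for some $h\geq1$. Let $U$ be the operator $\sum c(\xi)q^\xi\mapsto\sum c(a\xi)q^\xi$. Then
\[
c_x(a\xi)=\alpha_xc_x(\xi),\qquad\text{where}\quad\alpha_x=\delta(a)\prod_{\tau\notin\Sigma_S}\tau(a)^{m_\tau}.
\]
The number $\alpha_x$ is a $p$-adic unit. The product $\alpha_x\alpha_{x_S}$ depends only on $\det\rho$. It is therefore a fixed algebraic number $\alpha_0$, and a $p$-adic unit.

\subsection{Overconvergence}
Let $W_R$ be the domain defined by $|z_\tau|>R$ for $\tau\in\Sigma_S$. There is no condition at the other embeddings. We always take $R>|\tau(b)|$ for all $\tau$ and all $b\in\fd^{-1}$.

\begin{proposition}\label{prop:oc}
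If $x$ has weight $1$, then $f_x$ is the $q$-expansion of a form on some $W_R$. This form has the weights and the transformation law of the elements of $M_1(\varepsilon_x)$.
\end{proposition}

\begin{proof}
Put $n_j=(p-1)p^j$. The characters $\delta N^{n_j}$ of $\cO_S^\times$ tend to $\delta$ along a curve in the space of characters. By \ref{H1} and going-down, $x$ lies on a curve in $\Spec\T$ which is finite over that one. After passing to a subsequence, we get points $x_j\to x$ with these restrictions to $\cO_S^\times$, all defined over one finite extension of $\Q_p$. The forms $f_j=f_{x_j}$ lie in $M_{1+2n_j}(\varepsilon_x)$, have a common level, and tend to $f_x$ coefficientwise.

Give $\underline\omega_\tau$ the metric for which $\max(|s_\tau|,|s'_\tau|)=1$. Let $\|\cdot\|_R$ be the supremum norm over $W_R$; it is finite on classical forms by \ref{P3}. We have
\[
\alpha_{x_j}f_j(z)=(\Nm a)^{-1}\sum_{b\in\fd^{-1}/a\fd^{-1}}f_j\big((z+b)/a\big).
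\]
Each substitution maps $W_R$ into $W_{R'}$, where $R'=R|p|^{-h}$. In the normalization given by $q$-expansions, it multiplies $s_\tau$ by $1+\tau(b)/z_\tau$, which has absolute value $1$ on $W_R$ for $\tau\in\Sigma_S$. At the other embeddings the weights are fixed and the metrics change by a bounded factor. Hence $\|f_j\|_R\leq C\|f_j\|_{R'}$ with $C$ independent of $j$. Choose $c_j\in E^\times$ such that $\|c_jf_j\|_R$ is bounded above and away from zero.

Fix $R<R_1<R'$ and put $s=\prod_{\tau\in\Sigma_S}s_\tau$. In a toroidal compactification of deep level, cover the compact set $\{|z_\tau|\geq R_1\text{ for }\tau\in\Sigma_S\}$ by the interiors of finitely many affinoids lying above $W_R$. By \ref{P3}, we can arrange that each carries a section $\tilde s$ of finite level with $\sup|s/\tilde s-1|<1$. We can also take all these data over a finite extension of $\Q_p$.

The $c_jf_j/\tilde s^{2n_j}$ are bounded sections of a fixed line bundle. Restriction to a relatively compact affinoid is a compact operator, so a subsequence converges there. Since $(s/\tilde s)^{2n_j}\to1$ uniformly, the limits patch to a form $g$ on $W_{R_1}$. It is nonzero, because $\|c_jf_j\|_{R'}$ is bounded away from zero.

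As $c_{x_j}(1)=1$, the $c_j$ converge to some $c$, and $g$ has $q$-expansion $cf_x$. By Lemma~\ref{lem:conn}, $c\neq0$. Finally, let $\gamma\in\Gamma_1(\fm')\cap\Gamma_0(\prod v^n)$ with $n$ large. Then $\gamma$ preserves $W_{R_1}$, and $(\gamma^*s/s)^{2n_j}\to1$ there. So $g$ inherits the transformation law of the $f_j$.
\end{proof}

\subsection{Gluing}
If $x$ has weight $1$, the characters $\chi_v=\delta'_v/\delta_v$ are smooth. We call such an $x$ \emph{doubled} if $\chi_v\neq1$ for every $v\in S$ and every $x_I$ is a point of $\T$. The $x_I$ are then doubled as well.

\begin{proposition}\label{prop:glue}
If $x$ is doubled, then $f_x\in M_1(\varepsilon_x)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:oc}, all the $f_{x_I}$ are forms of the same weight on some $W_R$. Their coefficients satisfy $c_{x_I}=c_x\prod_{v\in I}\chi_v$.

Let $\psi$ be the character of $F_S$ which agrees with $e^{2\pi i\Tr(\cdot)}$ on $\fd^{-1}[1/S]$. For $H\in C_c^\infty(F_S)$ put
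\[
f_{I,H}=\sum_{\xi\in\cO_F[1/S]}c_{x_I}(\xi)\hat H(\xi)q^\xi .
\]
Suppose that $H$ is the characteristic function of $-b+a^n\fd^{-1}\cO_S$, with $b\in\fd^{-1}[1/S]$. Then $\hat H(y)$ is a constant times $\psi(by)\mathbf 1_{a^{-n}\cO_S}(y)$, so $f_{I,H}$ is a constant times $f_{x_I}((z+b)/a^n)$. This is a form on the domain defined by $|z_\tau+\tau(b)|>R|p|^{hn}$ for $\tau\in\Sigma_S$. By linearity, if $H=\bigotimes H_v$ and $n$ is large, then $f_{I,H}$ is a form on the domain
\begin{equation}\label{eq:domain}
|z_\tau-\tau(y)|>R|p|^{hn}\qquad(v\in S,\ \tau\in\Sigma_v,\ y\in\operatorname{supp}H_v).
\end{equation}

Now let $z$ be any point of the Berkovich space $(\PP^1)^\Sigma$. Let $B_v$ be the finite set of $y\in F_v$ such that $\tau(y)=z_\tau$ for some $\tau\in\Sigma_v$. Take $h_v,h'_v$ as in Lemma~\ref{lem:fourier} for $\chi_v$ and $B_v$, and put $H_I=\bigotimes_{v\notin I}h_v\otimes\bigotimes_{v\in I}h'_v$. Multiplying the identities $\hat h_v+\chi_v\hat h'_v=\mathbf 1_{\cO_v}$ gives
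\[
f_x=\sum_{I\subset S}f_{I,H_I}.
\]
The supports of $h_v$ and $h'_v$ are compact and avoid $B_v$. So for $n$ large, $z$ lies in the domain \eqref{eq:domain} for every $H_I$. Thus $f_x$ is the $q$-expansion of a form on a domain containing $z$.

Finitely many of these domains cover $(\PP^1)^\Sigma$, and the forms agree on the overlaps by Lemma~\ref{lem:conn}. Hence $f_x$ is classical. Its level and nebentypus are given by Proposition~\ref{prop:oc}.
\end{proof}

\subsection{A bound for the eigenvalues}

\begin{lemma}\label{lem:dim}
The dimension of the span of the eigenvectors of $U$ in $M_1(\eta)$ with $p$-adic unit eigenvalue is bounded independently of $\eta$.
\end{lemma}

\begin{proof}
Write $\fm'=\fm_0\mathfrak w$, with $\fm_0$ prime to $p$ and $\mathfrak w$ supported above $p$. Let $\mathcal X/\cO$ be Rapoport's smooth moduli scheme of level $\Gamma_1(\fm_0)$, with universal abelian scheme $\mathcal A$. Its special fibre $\overline X$ is open in a normal projective variety, with complement of codimension at least $2$ \cite{DP94,Cha90}. So vector bundles on $\overline X$ have finite-dimensional spaces of sections.

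Let $Z\subset\overline X$ be the divisor of the Hasse invariant of $\mathcal A[S^\infty]$, and let $\mathfrak Y$ be the formal completion of $\mathcal X\setminus Z$. Put
\[
\mathcal V=\bigotimes_{\tau\in\Sigma_S}\underline\omega_\tau\otimes\bigotimes_{\tau\notin\Sigma_S}\underline\omega_\tau^{k_\tau}\otimes\cO_{\mathcal A[\mathfrak w]} .
\]
This is a vector bundle on $\mathcal X$. The Igusa tower at $S$ attaches to $\eta$ a line bundle $\mathcal L_\eta$ on $\mathfrak Y$, over $\cO[\eta]$. In characteristic zero the $\Gamma_1(\mathfrak w)$-structures are open and closed in $\mathcal A[\mathfrak w]$. So restriction embeds $M_1(\eta)$ in $H^0(\mathfrak Y,\mathcal V\otimes\mathcal L_\eta)\otimes\C_p$.

Let $\Phi:\mathfrak Y\to\mathfrak Y$ be the quotient by the multiplicative part of $\mathcal A[a]$. It is finite flat of degree $\Nm a$. The isogeny (outside $S$) and its dual (at $S$) identify $\mathcal V\otimes\mathcal L_\eta$ with its pull-back under $\Phi$. Up to a unit, $U=(\Nm a)^{-1}\Tr_\Phi$. This operator is integral, since in Serre--Tate coordinates $\Phi$ is multiplication by $a$ on the formal torus at $S$ and the identity on the other factors.

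The reduction of $\mathcal V\otimes\mathcal L_\eta$, with its operator $U$, depends only on the reduction of $\eta$, for which there are finitely many possibilities. Fix one, and extend the reduction to a vector bundle $\mathcal F$ on $\overline X$. The map $\Phi$ extends to a finite endomorphism of $\overline X$, namely the quotient by the kernel of $\mathrm{Frob}^h$ on $\mathcal A[S^\infty]$. It satisfies $\Phi^*Z=p^hZ$. For some $c$, the operator $U$ extends to a map $\Phi_*\mathcal F\to\mathcal F(cZ)$. By the projection formula, it sends $H^0(\mathcal F(p^hjZ))$ into $H^0(\mathcal F((j+c)Z))$.

The span in the statement reduces to a space of the same dimension on which $U$ is bijective. If $j$ is the largest pole order along $Z$ in that space, then $j\leq\lceil j/p^h\rceil+c$. So the space lies in $H^0(\overline X,\mathcal F((2c+2)Z))$.
\end{proof}

\begin{proposition}\label{prop:bound}
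There are constants $r,C$ such that, for every doubled point $x$, the number $\alpha_x$ is an algebraic integer of degree at most $r$ over $\Q(\varepsilon_x)$, with all its conjugates of absolute value at most $C$.
\end{proposition}

\begin{proof}
We use the action of $\Aut(\C)$ on Hilbert modular forms through their Fourier coefficients, which permutes the weights and conjugates the nebentypus \cite[\S1]{Shi78}. Forms with algebraic integer coefficients span each space, and $U$ preserves them. So $\alpha_x$ and $\alpha_{x_S}$ are algebraic integers, by Proposition~\ref{prop:glue}.

For $\sigma\in\Aut(\C)$, the coefficient of $f_x^\sigma$ at $a^n$ is $\sigma(\alpha_x)^n$. Fourier coefficients grow polynomially, with an exponent which depends only on the weight. This bounds $|\sigma(\alpha_x)|$.

Let $K$ be a number field containing $\alpha_0$ and the conjugates of $F$. If $\sigma$ fixes $K(\varepsilon_x)$, then $f_x^\sigma\in M_1(\varepsilon_x)$ and $\sigma(\alpha_x)\sigma(\alpha_{x_S})=\alpha_0$. Both factors are integral and $\alpha_0$ is a $p$-adic unit, so $\sigma(\alpha_x)$ is a $p$-adic unit. By Lemma~\ref{lem:dim} it takes boundedly many values.
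\end{proof}

%======================================================================
\section{Hecke fields and the proof of Theorem~\ref{thm:A}}\label{sec:proof}

Suppose that there is an infinite set $\mathcal S$ of newforms without CM which satisfy (L) and (O) and are split at every $v\in S$. If $d$ is odd, we base change to a totally real quadratic extension in which the primes dividing $\fn p$ split, and we replace $S$ by the set of places above it. This operation is at most two-to-one, and it preserves all the hypotheses. So we assume that $d$ is even.

\subsection{A curve of split points}
Fix a square root $\gamma\in\cO$ of $1+2p$ congruent to $1$ modulo the maximal ideal. Put
\[
\ell=\log N/\log(\gamma^2):\cO_S^\times\to\Z_p .
\]
Since $\delta^2=(\delta/\delta')\det\rho$, condition (O) leaves finitely many possibilities for the restriction of $\delta$ to $\ker\ell$. After shrinking $\mathcal S$, there is a character $\kappa_0$ of finite order such that every member of $\mathcal S$ satisfies
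\begin{equation}\label{eq:line}
\delta|_{\cO_S^\times}=\kappa_0\cdot(\gamma^{-1-w}t)^{\ell}
\end{equation}
for some $t$. Let $\T_\Lambda$ be the base change of $\T$ to $\Lambda$ along \eqref{eq:line}. A point of $\T_\Lambda$ above $t=\gamma^{k-1}\zeta$, with $\zeta\in\mu_{p^\infty}$, has weight $k$. By \ref{H2} it comes from a newform if $k\geq2$ and $k\equiv w\pmod2$; we call such points \emph{arithmetic}.

The ring $\T_\Lambda$ is finite over $\Lambda$. So it has a quotient domain $\I\supset\Lambda$ in which a subset of $\mathcal S$ is Zariski dense. We may assume that $\I$ remains a domain when $\cO$ is enlarged. By Corollary~\ref{cor:comp} and density, $x_I$ is a point of $\T$ for every point $x$ of $\I$ and every $I\subset S$. Only finitely many points of $\I$ have CM, because the conditions $\tr\rho=\eta\tr\rho$ are closed and only finitely many quadratic characters $\eta$ can occur.

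Let $\alpha\in\T_\Lambda^\times$ be the function $x\mapsto\alpha_x$. The group $\ell(\cO_v^\times)$ is open for every $v\in S$. So the points of $\I$ above $t=\zeta$ are doubled once $\zeta$ has large order. By Proposition~\ref{prop:bound}, Lemma~\ref{lem:rigid} applies to $\alpha$ and to $\alpha_0/\alpha$, with $K=\Q$. We obtain monic polynomials $P,P'$ such that
\begin{equation}\label{eq:PP}
P(\alpha)=P'(\alpha_0/\alpha)=0
\end{equation}
in $\I$. Their coefficients are exponential polynomials $\sum c_jt^{s_j}$ in which the $c_j$ are algebraic integers.

\subsection{Galois conjugates}
Let $Z\subset\Spec\T_\Lambda[1/p]$ be the reduced closed subscheme defined by \eqref{eq:PP}, and let $Z_{k,\zeta}$ be its set of points above $t=\gamma^{k-1}\zeta$. Let $K'\subset\C$ be a finitely generated field which contains the conjugates of $F$, the values of $\omega$ and $\kappa_0$, the roots of unity of $\Q_p$, the number $\alpha_0$, and the numbers $c_j$ and $\gamma^{s_j}$ coming from $P$ and $P'$. Then $K_1=K'\cap\overline\Q$ is a number field.

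\begin{lemma}\label{lem:conj}
Let $k\geq2$ with $k\equiv w\pmod 2$. Conjugation of refined newforms by $\sigma\in\Aut(\C/K')$ maps $Z_{k,\zeta}$ bijectively onto $Z_{k,\sigma\zeta}$.
\end{lemma}

\begin{proof}
Let $x\in Z_{k,\zeta}$. The conjugate refined newform satisfies (L), its parameter satisfies \eqref{eq:line} with $t=\gamma^{k-1}\sigma\zeta$, and its eigenvalue $\alpha$ is $\sigma(\alpha_x)$. Since
\[
\sigma\big((\gamma^{k-1}\zeta)^{s_j}\big)=(\gamma^{k-1}\sigma\zeta)^{s_j},
\]
the equations \eqref{eq:PP} hold for $\sigma(\alpha_x)$ at this value of $t$. Their coefficients are $p$-adic integers. So $\sigma(\alpha_x)$ and $\alpha_0/\sigma(\alpha_x)$ are both $p$-adically integral, and $\sigma(\alpha_x)$ is a unit. The values at $a$ of the local parameters are integral, and their product is a unit. Hence the conjugate is ordinary at every $v\in S$, and it defines a point of $Z_{k,\sigma\zeta}$.
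\end{proof}

Let $Z'$ be the union of the one-dimensional components of $Z$. It is finite flat over $\Lambda[1/p]$ and contains $\Spec\I[1/p]$. Choose $k_0\geq2$, with $k_0\equiv w\pmod2$, so large that for all $k\geq k_0$ and all $\zeta$ the following hold: $Z_{k,\zeta}\subset Z'$, the scheme $Z'$ is \'etale over $\Lambda[1/p]$ at the points of $Z_{k,\zeta}$, and no point of $\I$ in $Z_{k,\zeta}$ has CM. This is possible because only finitely many values of $t$ are exceptional.

For $g\in G_F$, let $\Phi_g\in\Lambda[1/p]$ be the trace from $Z'$ of $(\tr\rho(g))^2/\det\rho(g)$. For $i\geq0$ put
\[
\Phi_g(i,\zeta)=\Phi_g(\gamma^{k_0+2i-1}\zeta)=\sum_{x\in Z_{k_0+2i,\zeta}}\frac{(\tr\rho_x(g))^2}{\det\rho_x(g)} .
\]

\begin{lemma}\label{lem:terms}
There is an integer $B$ such that, for every prime $\fq\nmid\fn p$, the sequence $i\mapsto\Phi_{\Frob_\fq}(i,1)$ is a linear combination of at most $B$ geometric sequences.
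\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{\Frob_\fq}$. Each summand of $\Phi(i,\zeta)$ is the square of the absolute value of the trace of a unitary Satake parameter, and so are its conjugates. Together with the integrality of Hecke eigenvalues \cite[\S2]{Shi78} and Lemma~\ref{lem:conj}, this gives:
\begin{enumerate}[label=(\alph*)]
\item $\Phi(i,\zeta)$ is totally real, and its conjugates are bounded independently of $i$ and $\zeta$;
\item $(\Nm\fq)^{2i+c}\,\Phi(i,\zeta)$ is an algebraic integer, for a constant $c$;
\item $\sigma\Phi(i,\zeta)=\Phi(i,\sigma\zeta)$ for $\sigma\in\Aut(\C/K')$, so that $\Phi(i,\zeta)\in K_1(\zeta)$.
\end{enumerate}
Apply Lemma~\ref{lem:rigid}, with $K=K_1$ and $r=1$, to $(\Nm\fq)^c\,\Phi(\gamma^{k_0-1}t)$. We get $\Phi(\gamma^{k_0-1}t)=\sum_jb_jt^{e_j}$, with $b_j\neq0$ and distinct $e_j\in\Z_p$. The numbers $\beta_j=\gamma^{2e_j}$ are distinct, and
\[
\Phi(i,\zeta)=\sum_jb_j\beta_j^i\zeta^{e_j}.
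\]
We have to bound the number of $\beta_j$ independently of $\fq$. If the $e_j$ are distinct modulo $p^n$, then
\[
b_j\beta_j^i=p^{-n}\sum_{\zeta^{p^n}=1}\zeta^{-e_j}\Phi(i,\zeta).
\]
By (c) this lies in $K_1$ for all $i\geq0$, so $\beta_j\in K_1$. Letting $i\to\infty$, we see from (a) that all conjugates of $\beta_j$ have absolute value at most $1$, and from (b) that $(\Nm\fq)^2\beta_j$ is integral.

Since $\Phi(i,\zeta)$ is real, its Fourier coefficient at $-e_j$ modulo $p^n$ is nonzero for all large $n$. So $-e_j$ is one of the exponents, and the same bounds hold for $\beta_j^{-1}$.

Put $d_1=[K_1:\Q]$. We have shown that $\beta_j\in K_1$ has absolute value $1$ at every place, except at the primes above the residue characteristic of $\fq$. There are at most $d_1$ of these, and at each of them $|\operatorname{ord}\beta_j|\leq2dd_1$. By Kronecker's theorem, there are at most $B=|\mu(K_1)|\,(4dd_1+1)^{d_1}$ such numbers.
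\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
By Lemma~\ref{lem:terms}, the Hankel determinant
\begin{equation}\label{eq:hankel}
\det\big(\Phi_g(i+j,1)\big)_{0\leq i,j\leq B}
\end{equation}
vanishes when $g$ is a Frobenius element. By the Chebotarev density theorem it vanishes for all $g\in G_F$.

Let $H$ be the Zariski closure of the image of $G_F$ in $\prod_x\PGL_2$, where $x$ runs over the sets $Z_i=Z_{k_0+2i,1}$ for $0\leq i\leq2B$. It is reductive, since the $\rho_x$ are irreducible. The $\phi_i(g)=\Phi_g(i,1)$ extend to regular functions on $H$, and \eqref{eq:hankel} vanishes on $H$.

Choose a point $x_i\in Z_i$ lying on $\I$. It does not have CM and its Hodge--Tate weights are distinct, so $H$ maps onto the factor $\PGL_2$ at $x_i$. Let $H_i$ be the simple factor of $H^\circ$ with nontrivial image there. Suppose that $H_i$ also has nontrivial image at some $x\in Z_j$. Then $\mathrm{ad}^0\rho_x$ and $\mathrm{ad}^0\rho_{x_i}$ are isomorphic on an open subgroup of $G_F$. Comparing Hodge--Tate weights at $S$ gives $j=i$.

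Thus the $H_i$ are distinct, $\phi_j(h_0\cdots h_{2B})=\phi_j(h_j)$ for $h_i\in H_i$, and $\phi_j$ is not constant on $H_j$. So the map $(\phi_0,\dots,\phi_{2B}):H\to\A^{2B+1}$ is dominant. The Hankel determinant is a nonzero polynomial in these coordinates, and we have a contradiction. \qed

%======================================================================
\section{Applications}\label{sec:appl}

\subsection{Finiteness statements}

\begin{corollary}\label{cor:finite}
\leavevmode
\begin{enumerate}
\item Let $F_v=\Q_p$. Fix the central character, the conductor away from $v$ and the weights outside $\Sigma_v$. Then only finitely many newforms without CM are split at $v$.
\item Only finitely many newforms of given level and parallel weight are without CM and split at all the places above $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Theorem~\ref{thm:A} with $S=\{v\}$. For (2), let $S$ be the set of all places above $p$. The level leaves finitely many possibilities for $\omega$ and for the character $N^{1-k}\delta/\delta'$ of $\cO_S^\times$, and we apply Theorem~\ref{thm:A} to each.
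\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
By \cite{Hid89}, $\J$ is finite over a component of the weight algebra and dominates it, and its points of arithmetic weight are classical. Suppose that $\rho_\J|_{G_v}$ is a sum of two characters and that $\J$ does not have CM. Then there is a dense open subset $\mathcal U\subset\Spec\J[1/p]$ at whose points $\rho_x|_{G_v}$ is a sum of two characters and $\rho_x$ is not induced. Points of parallel weight $2$ with arbitrary nebentypus are dense, so there is one such point $x$ in $\mathcal U$.

Take $S=\{v\}$, and $\ell,\gamma$ as in Section~\ref{sec:proof}. Consider the curve in weight space through the weight of $x$ on which $\delta_v|_{\cO_v^\times}$ is multiplied by $t^\ell$, while the determinant and the weight characters at the other places are fixed. By going-down, $x$ lies on an irreducible curve in $\Spec\J[1/p]$ which maps onto it. All but finitely many points of this curve lie in $\mathcal U$.

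Its points above $t=\gamma^{k-2}$, for even $k\geq2$, are newforms of weight $k$ on $\Sigma_v$ and $2$ elsewhere, with fixed central character and bounded conductor away from $v$. They satisfy (L) and (O) for fixed data. Infinitely many of them are split at $v$ and without CM, which contradicts Theorem~\ref{thm:A}. \qed

\subsection{Density of the exceptional weights}

\begin{corollary}\label{cor:density}
Fix $p$ and a level. Consider the weights $(k_\tau)\in\Z_{\geq2}^\Sigma$ for which some newform of this level and weight, without CM, is ordinary at all the places above $p$ and split at one of them. These weights form a set of density zero.
\end{corollary}

\begin{proof}
We may fix $\omega$, a place $v\mid p$, and an irreducible component $Y$ of the locus in Hida's Hecke algebra where $\det\rho=\omega\cyc^{-1-w}$. We may assume that $Y$ contains a newform without CM. The proof of Theorem~\ref{thm:B} applies to $Y$, starting from a point of parallel weight $2+w$. It shows that the generic representation on $Y$ is not split at $v$.

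At a split point we have
\[
\tr\big[(\rho(g)-\delta'_v(g))(\rho(g')-\delta_v(g'))\rho(g'')\big]=0\qquad(g,g'\in G_v,\ g''\in G_F).
\]
This is a closed condition. If it held on all of $Y$, then $\delta'_v$, as well as $\delta_v$, would be a subcharacter of the generic representation, which would then be split; see \cite[Lemma~2.3]{Die26}. So the split points lie in a proper closed subset of $Y$. Their characters $\delta|_{(\cO_F\otimes\Z_p)^\times}$ are therefore zeros of a nonzero power series.

These characters have the form $\theta\prod_\tau\tau^{m_\tau}$, with $\theta$ in a finite set. For fixed $\theta$, the power series restricts to a nonzero analytic function of $(m_\tau)$ on each sufficiently small ball in $\Z_p^\Sigma$ which corresponds to the component of weight space below $Y$. Its zeros form a closed set of Haar measure zero, and the integer points of such a set have density zero.
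\end{proof}

%======================================================================
\end{document}
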